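# The Kirchhoff ellipse of aspect ratio three is nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kirchhoff's elliptical vortex is stable when its aspect ratio λ is less than 3, as long as the vorticity stays confined, and unstable when λ > 3. At λ = 3 there is no exponentially growing mode and the second variation of the energy is degenerate. We prove that this ellipse is nonlinearly unstable. Analytic perturbations of size $a$ reach a fixed $L^1$ distance from all rigid motions of the ellipse in time comparable to $1/a$. We also show that the stability threshold just below the critical ratio is of exact order $3-\lambda$, and we construct a patch that converges to the critical ellipse at the exact rate $1/t$.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. Put $G\omega=-\frac1{2\pi}\log|\cdot|*\omega$ and $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. The planar Euler equation is
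$$\partial_t\omega+\{\omega,G\omega\}=0 .$$
Bounded, compactly supported data have a unique global solution $\omega\in C(\mathbb R;L^1)$, transported by area-preserving homeomorphisms [16]. The flow conserves $\int\omega$, $\int x\omega$ and
$$J(\omega)=\int j\,\omega,\quad j(x)=\tfrac12|x|^2,\qquad E(\omega)=\tfrac12\int\omega\,G\omega .$$
For a set $D$ we write $E(D)=E(1_D)$ and $J(D)=J(1_D)$.

For $0<q<1$, let $K_q$ be the filled ellipse centred at $0$ with semi-axes $1+q$ and $1-q$ along the coordinate axes. Its aspect ratio is $\lambda=\frac{1+q}{1-q}$. The patch $1_{K_q}$ rotates rigidly with angular velocity $\Omega_q=\frac{1-q^2}4$. Set
$$K_*=K_{1/2},\qquad \delta=q-\tfrac12,\qquad\text{so that}\quad \lambda-3=8\delta+O(\delta^2).$$

### Previous results

Love [9] showed in 1893 that exponentially growing modes exist exactly when $\lambda>3$. Wan [13] and Tang [12] proved nonlinear orbital stability in $L^1$ for $\lambda<3$. Their energy argument applies for as long as the vorticity remains in a suitable bounded region. Guo, Hallstrom and Spirn [6] proved nonlinear instability for $\lambda>3$, starting from Love's growing modes. See [1, 3] for recent accounts.

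Non-elliptical rotating patches bifurcate from the ellipses at Love's thresholds [2, 7]. These branches and their stability have been studied numerically [8, 10].

Neither the stability proof nor the instability proof covers $\lambda=3$. To my knowledge this case has remained open.

### New results

Let $\mathcal A_q$ be the set of compactly supported measurable $\omega$ with $0\le\omega\le1$ whose integrals against $1$, $x$ and $|x|^2$ equal those of $1_{K_q}$. This class is invariant under the flow.

The moment conditions are only a normalisation. The ratio $J(K_q)/|K_q|^2$ increases strictly with $q$, so they can be arranged near $K_*$ by a translation, a dilation and a choice of $q$.

Define the orbital distance and the escape time by
$$d_q(\omega)=\inf_{y\in\mathbb C,\ \theta\in\mathbb R}\|\omega-1_{y+e^{i\theta}K_q}\|_{L^1},\qquad T_{\rm esc}(\omega_0)=\inf\{t\ge0:\ d_q(\omega(t))\ge\varepsilon_0\}.$$
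Here $\varepsilon_0>0$ is a small absolute constant, fixed in the proofs.

Section 2 constructs domains $D_{a,b}$, depending also on $q$, with $1_{D_{a,b}}\in\mathcal A_q$. Their boundaries are analytic and lie within $O(|a|+|b|)$ of $\partial K_q$ in every $C^m$ norm. To first order, the area displaced per unit elliptic angle $\eta$ is $a\cos3\eta+b\sin3\eta$. Write $D_a=D_{a,0}$.

**Theorem 1 (instability at λ = 3).** *Let $q=\frac12$. There are $c,C>0$ such that, for all small $a_0>0$,*
$$c/a_0\le T_{\rm esc}(1_{D_{a_0}})\le C/a_0 .$$

The upper bound follows from a criterion that requires no regularity and is uniform across the threshold.

**Theorem 2 (excess energy forces escape).** *Let $|\delta|\le\varepsilon_0$, and let $\omega_0\in\mathcal A_q$ be supported within distance $\varepsilon_0$ of $K_*$. If $\mathcal E:=E(\omega_0)-E(K_q)>0$, then $T_{\rm esc}(\omega_0)\le C\mathcal E^{-1/4}$.*

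**Theorem 3 (sharp threshold below λ = 3).** *Fix $k>0$, let $\delta<0$ be sufficiently close to $0$, and let $\omega_0=1_{D_{0,k\delta}}$.*

1. *If $k<\sqrt{7/10}$, then $d_q(\omega(t))\le C|\delta|^{1/2}$ for as long as the support stays in $B=\{|x|\le\frac85\}$. It stays there at least until time $c/|\delta|$.*
2. *If $k>\sqrt{7/10}$, then $T_{\rm esc}(\omega_0)\le C_k|\delta|^{-1/2}$, and the support stays in $B$ until the escape time.*

*Moreover, there is $c_0>0$ such that the conclusion of (1) holds for every $\omega_0\in\mathcal A_q$ that equals $1_{K_q}$ outside the $c_0|\delta|$-neighbourhood of $\partial K_q$.*

The support proviso in (1) is of the same kind as in [12, 13]. The instability statements have no such proviso.

**Theorem 4 (algebraic relaxation).** *There is a bounded measurable set $D$ such that the solution with datum $1_D$ satisfies*
$$\frac c{1+t}\le d_{1/2}(\omega(t))\le\|\omega(t)-1_{e^{3it/16}K_*}\|_{L^1}\le\frac C{1+t}\qquad(t\ge0).$$

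No regularity of $\partial D$ is claimed in Theorem 4.

### Method

We use the idea by which Yamazaki [15] treated the KP-I line soliton at its critical speed. One follows the bifurcating direction on a level set of the conserved quantities, computes the first nonzero term of the energy along it, and uses coercivity in the remaining directions.

Here that term is $\frac{135\pi}{224}a^4$. Stable ellipses are constrained local *maximisers* of $E$, so this sign is destabilising, in contrast to [15].

To obtain instability we use a monotone functional of the kind introduced for solitary waves in [4, 5, 11]. The reduction of rough perturbations to the boundary follows the approach of [12, 14]. We also prove that the support stays confined until escape, so we never need to propagate boundary regularity.

## 2. The energy along the neutral direction

### 2.1. The ellipse

We use elliptic coordinates
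$$x=e^{s+i\eta}+qe^{-s-i\eta},\qquad dx=g\,ds\,d\eta,\qquad g=e^{2s}+q^2e^{-2s}-2q\cos2\eta .$$
Then $\partial K_q=\{s=0\}$. Put $g_0=g|_{s=0}$.

Let $\Psi^q=G1_{K_q}+\Omega_qj-\mu_q$ be the relative stream function, with the constant $\mu_q$ chosen so that it vanishes on $\partial K_q$. Inside $K_q$ it equals
$$\frac{(1-q^2)^2}8\Big(1-\frac{x_1^2}{(1+q)^2}-\frac{x_2^2}{(1-q)^2}\Big).$$
Outside it equals
$$\Psi^e(s,\eta)=\Omega_q\Big[-2s+q(1-e^{-2s})\cos2\eta+\tfrac12(e^{2s}-1)+\tfrac{q^2}2(e^{-2s}-1)\Big].\tag{2.1}$$
In particular, $\partial_s\Psi^q=-\Omega_qg_0$ on $\partial K_q$. Write $\Psi_*=\Psi^{1/2}$.

**Lemma 5.** *We have $\Psi_*<0$ on $B\setminus K_*$.*

*Proof.* On the positive real axis, with $X=e^{2s}$,
$$\tfrac{16}3\Psi_*=-\log X+\tfrac12(X-1)+\tfrac38(1-X^{-1}).$$
The derivative $(2X-1)(2X-3)/(8X^2)$ is negative for $1\le X<\frac32$, that is, for $\frac32\le x<\sqrt{8/3}$. Hence $\Psi_*(\frac85)<0$.

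Parametrising $K_*$ by $x=z+\bar z/2$ with $|z|\le1$ shows that all moments $\int_{K_*}x^n$ are real and nonnegative. For $|x|>\frac32$,
$$2\pi G1_{K_*}(x)=-|K_*|\log|x|+\sum_{n\ge1}\frac{\operatorname{Re}x^{-n}}n\int_{K_*}y^n\,dy .$$
So the maximum of $\Psi_*$ on $\partial B$ is attained at $x=\frac85$. Since $\Delta\Psi_*=\frac38>0$ outside $K_*$, the strong maximum principle finishes the proof. ∎

### 2.2. Analytic perturbations

Consider the Banach space of mean-zero, $2\pi$-periodic functions that are real on $\mathbb R$ and bounded and holomorphic in $|\operatorname{Im}\eta|<\frac1{10}$. For small $u$ in this space and $q$ near $\frac12$, define $h$ by
$$\int_0^{h(\eta)}g(s,\eta)\,ds=u(\eta).$$
Let $K_q[u]$ be the domain bounded by $s=h(\eta)$. It has the same area as $K_q$. Put
$$F(u)=(E+\Omega_qJ)(K_q[u])-(E+\Omega_qJ)(K_q),$$
$$\Phi(u)=\big(G1_{K_q[u]}+\Omega_qj-\mu_q\big)\big|_{s=h(\eta)} .$$
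The first variation of $F$ is
$$DF(u)\dot u=\int_0^{2\pi}\Phi(u)\,\dot u\,d\eta.\tag{2.2}$$

Let $\Lambda$ multiply $\cos n\eta$ and $\sin n\eta$ by $n$. Let $\mathcal T$ multiply them by $q^n$ and $-q^n$ respectively. All Fourier multipliers below are taken to annihilate constants. Set $U_l=\int_0^hs^lg\,ds$. We claim that
$$\Phi(u)=\Big[\Psi^e(s,\eta)+e^{-s\Lambda}\sum_{l\ge0}\frac{\Lambda^{l-1}\big(1+(-1)^l\mathcal T\big)}{2\,l!}U_l\Big]_{s=h(\eta)}.\tag{2.3}$$

To see this, note that for $s>s'$,
$$-\log|x-x'|=-s+\sum_{n\ge1}\frac{e^{-ns}}n\Big[e^{ns'}\cos n(\eta-\eta')+q^ne^{-ns'}\cos n(\eta+\eta')\Big].\tag{2.4}$$
Integrating against $1_{K_q[u]}-1_{K_q}$ identifies the bracket in (2.3) with $G1_{K_q[u]}+\Omega_qj-\mu_q$ for large $s$.

By shifting the contour, the $n$-th Fourier coefficient of $\int_0^he^{\pm ns'}g\,ds'$ is $O(e^{-n(1/10-\|h\|)})$, where $\|h\|$ is the supremum over the strip. The series therefore converges for $s>-\frac1{20}$. By unique continuation the identity holds down to $s=h(\eta)$. This proves (2.3). It also shows that $\Phi$ is analytic in $(u,q)$ with values in any $C^m$.

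The linear part of $\Phi$ is
$$\Phi_1=-\Omega_q+\tfrac12\Lambda^{-1}(1+\mathcal T).$$
Thus $\Phi_1\cos n\eta=-\alpha_n\cos n\eta$, where
$$\alpha_n=\Omega_q-\frac{1+q^n}{2n},\qquad\alpha_3=-\tfrac38\delta+O(\delta^2).\tag{2.5}$$
At $q=\frac12$ we also have
$$\Phi_1\sin3\eta=-\tfrac1{24}\sin3\eta.\tag{2.6}$$

### 2.3. The quartic coefficient

In this subsection $q=\frac12$. Then $g_0=\frac54-\cos2\eta$ and $g=g_0+\frac32s+\frac52s^2+O(s^3)$. Put
$$Y=\cos3\eta,\qquad V=\frac{Y^2}{2g_0}.$$
For $u=aY$ we have $aY=g_0h+\frac34h^2+\frac56h^3+O(a^4)$. Hence
$$h=\frac{aY}{g_0}-\frac{3a^2Y^2}{4g_0^3}+O(a^3),\qquad U_1=a^2V-\frac{a^3Y^3}{4g_0^3}+O(a^4),\qquad U_2=\frac{a^3Y^3}{3g_0^2}+O(a^4).$$
By (2.1),
$$\Psi^e(h,\eta)=\tfrac3{16}\big[-g_0h+g_0h^2+\tfrac{4-2g_0}3h^3\big]+O(a^4).$$
The term $l=0$ in (2.3) is $\frac3{16}aYe^{-3h}$. Adding the terms $l=1,2$ gives
$$\begin{aligned}\Phi(aY)={}&\tfrac3{16}\Big[\big(\tfrac34-2g_0\big)h^2+\big(\tfrac{23}6g_0-\tfrac1{12}\big)h^3\Big]\\&+\tfrac12(1-\mathcal T)U_1-\tfrac h2\Lambda(1-\mathcal T)U_1+\tfrac14\Lambda(1+\mathcal T)U_2+O(a^4).\end{aligned}$$

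Write this as $a^2R+a^3\widetilde R+O(a^4)$. Up to an additive constant,
$$R=\frac{9Y^2}{64g_0^2}-\frac14V-\frac12\mathcal TV.\tag{2.7}$$
Using $\Lambda Y=3Y$ and $\mathcal TY=Y/8$, we also get
$$\int Y\widetilde R=\int Y^4\Big[-\frac{27}{128g_0^4}+\Big(\frac{35}{64}-\frac7{64}\Big)\frac1{g_0^3}+\Big(\frac{23}{32}+\frac9{32}\Big)\frac1{g_0^2}\Big]-\int V\Lambda(1-\mathcal T)V.\tag{2.8}$$

For $k\ge0$ let $\Gamma_p(k)=\frac1{2\pi}\int g_0^{-p}\cos2k\eta\,d\eta$. Differentiate the identity
$$\frac1{2\pi}\int\frac{\cos2k\eta}{A-\cos2\eta}\,d\eta=\frac{(A-\sqrt{A^2-1})^k}{\sqrt{A^2-1}}$$
at $A=\frac54$ to obtain
$$\Gamma_1=\tfrac43\,2^{-k},\qquad\Gamma_2=\tfrac{16}9\,2^{-k}\big(k+\tfrac53\big),\qquad\Gamma_3=\tfrac{32}{27}\,2^{-k}\big(k^2+5k+\tfrac{22}3\big),$$
$$\Gamma_4=\tfrac{128}{243}\,2^{-k}\big(k^3+10k^2+\tfrac{113}3k+\tfrac{490}9\big).$$

The mean of $Y^4g_0^{-p}$ is $\frac38\Gamma_p(0)+\frac12\Gamma_p(3)+\frac18\Gamma_p(6)$. For $p=2,3,4$ this equals $\frac{53}{32}$, $\frac{23}4$ and $21$. The first integral on the right of (2.8) is therefore $-\frac{33\pi}{64}$.

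For $k\ge1$, the coefficient of $\cos2k\eta$ in $Y^2g_0^{-p}$ is $\Gamma_p(k)+\frac12\Gamma_p(|k-3|)+\frac12\Gamma_p(k+3)$. This gives the cosine coefficients of the even, $\pi$-periodic functions $V$ and $R$ in the table below. The last column defines a function $v=\sum_{k\ge1}v_{2k}\cos2k\eta$, which belongs to our Banach space.

| $k$ | $V_{2k}$ | $R_{2k}$ | $\alpha_{2k}$ | $v_{2k}$ |
|---|---|---|---|---|
| $1$ | $\frac7{16}$ | $\frac{21}{64}$ | $-\frac18$ | $-\frac98$ |
| $2$ | $\frac{11}{32}$ | $\frac{333}{1024}$ | $\frac7{128}$ | $\frac{333}{56}$ |
| $\ge3$ | $\frac{27}8\,2^{-k}$ | $\frac{27}{64}\,2^{-k}(3k-4-4^{1-k})$ | $\frac{3k-4-4^{1-k}}{16k}$ | $\frac{27}4\,k\,2^{-k}$ |

Also $\int V=\frac{3\pi}4$. The function $v$ was chosen so that
$$R+\Phi_1v=\tfrac3{16}\cos2\eta+\text{const},\qquad\pi v_2+\tfrac32\int V=0.\tag{2.9}$$

Since $\int YR=0$, formula (2.2) gives
$$F(aY+a^2v)=\kappa a^4+O(a^5),\qquad\kappa=\tfrac14\int Y\widetilde R+\int Rv+\tfrac12\int v\,\Phi_1v .$$
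Explicitly,
$$\frac\kappa\pi=-\frac{33}{256}+\sum_{k\ge1}\Big[R_{2k}v_{2k}-\frac12\alpha_{2k}v_{2k}^2-\frac k2(1-4^{-k})V_{2k}^2\Big].$$
The terms $k=1$ and $k=2$ are $-\frac{741}{2048}$ and $\frac{12273}{14336}$. For $k\ge3$ the term is $\frac{729}{512}k(3k-8)4^{-k}$. These sum to $\frac{243}{1024}$, because $\sum_{k\ge3}k4^{-k}=\frac5{72}$ and $\sum_{k\ge3}k^24^{-k}=\frac{13}{54}$. Therefore
$$\kappa=\pi\,\frac{-1848-5187+12273+3402}{14336}=\frac{135\pi}{224}>0.\tag{2.10}$$

### 2.4. The domains $D_{a,b}$

For $q$ near $\frac12$, let $D_{a,b}=K_q[u_{a,b}]$ with
$$u_{a,b}=a\cos3\eta+b\sin3\eta+a^2v+p_1\cos\eta+p_2\sin\eta+p_3\cos2\eta .$$
On $\partial K_q$ we have
$$x_1=(1+q)\cos\eta,\qquad x_2=(1-q)\sin\eta,\qquad|x|^2=1+q^2+2q\cos2\eta .$$
The implicit function theorem therefore gives a unique small analytic $p=p(a,b,q)$ such that $1_{D_{a,b}}\in\mathcal A_q$. It satisfies $p=O(a^2+b^2)$.

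By uniqueness, $D_a$ is symmetric under $x_2\mapsto-x_2$, $D_{0,b}$ is symmetric under $x_1\mapsto-x_1$, and $D_{-a}=-D_a$.

Write $u_a=u_{a,0}$, let $h_a$ be the corresponding graph, and let $z_a(\eta)$ be the boundary point with angle $\eta$. Define
$$f(a)=E(D_a)-E(K_q),\qquad\Omega(a)=\Omega_q-\tfrac38a^2,$$
$$\Psi_a=G1_{D_a}+\Omega(a)j-\mu(a),\qquad r_a=\Psi_a\circ z_a,$$
where the constant $\mu(a)$ gives $r_a$ mean zero. From now on,
$$\rho=(a^2+|\delta|)^{1/2},\qquad\nu=\tfrac{3\pi}{16}.$$

**Proposition 6.** *For small $\rho$,*
$$f(a)=a^2\big(\nu\delta+\kappa a^2+O(\rho^4)\big),\qquad f'(a)=a\big(2\nu\delta+4\kappa a^2+O(\rho^4)\big),$$
$$\|r_a\|_{C^1}\le C|a|\rho^2,\qquad\|\partial_ar_a\|_{C^0}\le C\rho^2 .$$

*Proof.* First let $\delta=0$. By symmetry $p_2=0$ and $p_1$ is odd in $a$. Since $\partial_s|x|^2=\frac32$ at $s=0$, the constraint on $J$ reads
$$\pi(a^2v_2+p_3)+\tfrac32a^2\int V=O(a^3).$$
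By (2.9), $p=O(a^3)$. As $\Phi(u_a)=O(a^2)$, we get $f(a)=F(u_a)=\kappa a^4+O(a^5)$.

Up to a constant, $r_a=\Phi(u_a)-\frac3{16}a^2|z_a|^2$. By (2.9), $r_a=O(a^3)$.

For general $q$, both $f$ and $r_a$ are analytic in $(a,\delta)$ and vanish at $a=0$. The function $f$ is even in $a$, and its $a^2$ coefficient is $-\frac\pi2\alpha_3=\nu\delta+O(\delta^2)$. Taylor's theorem gives all four estimates. ∎

## 3. Coercivity for rough vorticities

Constants $c,C$ are independent of the small number $\varepsilon_0$ unless stated otherwise. Call $\omega\in\mathcal A_q$ *close* if
$$|\delta|\le\varepsilon_0,\qquad\operatorname{supp}\omega\subset B,\qquad d:=d_q(\omega)\le\varepsilon_0 .$$

For close $\omega$, define $\theta$ modulo $\pi$ by $e^{-2i\theta}\int x^2\omega>0$, where $x^2$ is the complex square. Set $w(x)=\omega(e^{i\theta}x)$. Then
$$\|w-1_{K_q}\|_1\le Cd.\tag{3.1}$$
Indeed, an optimal ellipse $y+e^{i\theta'}K_q$ meets $B$, so it lies in a fixed disc. Comparing first moments gives $y=O(d)$. Comparing second moments then gives $\theta'=\theta+O(d)$ modulo $\pi$.

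Let $\phi=\frac89\operatorname{Re}(x^3-\frac32x)$, which equals $\cos3\eta$ on $\partial K_*$. The function $M(a)=\int_{D_a}\phi$ satisfies $M(0)=0$ and $M'(a)=\pi+O(\rho)$. Define $a$, $\sigma$ and $N\ge0$ by
$$M(a)=\int\phi\,w,\qquad\sigma=w-1_{D_a},\qquad N^2=\int\operatorname{dist}(x,\partial D_a)\,|\sigma|\,dx .$$
Replacing $\theta$ by $\theta+\pi$ changes the sign of $a$.

We have $\sigma\le0$ in $D_a$ and $\sigma\ge0$ outside. Moreover,
$$\int\sigma\chi=0\qquad\text{for }\chi\in\{1,\ x_1,\ x_2,\ j,\ x_1x_2,\ \phi\}.\tag{3.2}$$
Since $|\sigma|\le1$, we have $\|\sigma\|_1\le Cr+N^2/r$ for every $r>0$. Together with (3.1), this gives
$$\|\sigma\|_1\le CN,\qquad|a|+N^2\le Cd,\qquad d\le C(|a|+N).\tag{3.3}$$

**Proposition 7.** *If $\varepsilon_0$ is small, every close $\omega$ satisfies*
$$E(\omega)-E(K_q)+cN^2\le a^2\big(\nu\delta+\kappa a^2+C\rho^4\big).\tag{3.4}$$

*Proof.* We may assume $N>0$. Below, $o(1)$ tends to zero with $\varepsilon_0$, uniformly in $\omega$. By (3.2),
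$$E(\omega)-E(K_q)=f(a)+\int\Psi_a\sigma+E(\sigma).\tag{3.5}$$

*Step 1: the linear term.* Fix a smooth cutoff $\zeta(s)$, supported in $|s|<\frac1{10}$ and equal to $1$ near $0$. The function $\widetilde\Psi=\Psi_a-\zeta(s)r_a(\eta)$ vanishes on $\partial D_a$, and $\|\widetilde\Psi-\Psi_*\|_{C^1(B)}=o(1)$.

By Lemma 5 and the identity $\partial_s\Psi_*=-\frac3{16}g_0$ on $\partial K_*$, the function $\widetilde\Psi$ is positive inside $D_a$ and negative outside it in $B$. Its modulus is comparable to $\operatorname{dist}(\cdot,\partial D_a)$. Hence
$$H:=-\int\widetilde\Psi\sigma\asymp N^2,\qquad\int\Psi_a\sigma=-H+O(|a|\rho^2N).\tag{3.6}$$

*Step 2: localisation.* Let $\sigma'$ be the restriction of $\sigma$ to the strip $\Sigma=\{|s-h_a(\eta)|\le\sqrt N\}$. Then $\|\sigma-\sigma'\|_1\le CN^{3/2}$.

Both $\sigma$ and $\sigma'$ are bounded by $1$ and have $L^1$ norm $O(N)$. Their potentials are therefore $O(N|\log N|)$ on $B$. It follows that $E(\sigma)=E(\sigma')+o(N^2)$.

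*Step 3: projection onto the boundary.* Put
$$y_\pm(\eta)=\int_{\pm(s-h_a)>0}|\sigma'|\,g\,ds,\qquad y=y_+-y_- .$$
In the variable $\tau=\int_{h_a}^sg\,ds'$ we have $|\widetilde\Psi|\ge(\frac3{16}-o(1))|\tau|$ on $\Sigma$. A function on $(0,\infty)$ with values in $[0,1]$ and integral $m$ has first moment at least $m^2/2$. Hence
$$H\ge\big(\tfrac3{32}-o(1)\big)\int(y_+^2+y_-^2)\,d\eta\ge\big(\tfrac3{32}-o(1)\big)\|y\|_2^2.\tag{3.7}$$
In particular $\|y_\pm\|_2\le CN$.

In $E(\sigma')$, replace $\log|x-x'|$ by its value at the points of $\partial K_*$ with the same angles $\eta,\eta'$. For $x,x'\in\Sigma$ the error is at most $C(1+|\log|\eta-\eta'||)$, with distance measured on the circle. The error is also $o(1)$ uniformly away from $\eta=\eta'$.

The error is thus bounded by a convolution kernel with $L^1$ norm $o(1)$. Young's inequality and (2.4) give, with $\mathcal T$ taken at $q=\frac12$,
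$$E(\sigma)=\tfrac12\big\langle y,\tfrac12\Lambda^{-1}(1+\mathcal T)y\big\rangle+o(N^2).$$

*Step 4: the spectral gap.* On $\partial K_*$, the six functions in (3.2) span the same space as
$$1,\quad\cos\eta,\quad\sin\eta,\quad\cos2\eta,\quad\sin2\eta,\quad\cos3\eta .$$
So the corresponding six Fourier coefficients of $y$ are $o(N)$.

On the remaining modes, $\frac12\Lambda^{-1}(1+\mathcal T)$ has eigenvalue $\frac7{48}$ on $\sin3\eta$, and eigenvalues at most $\frac{17}{128}<\frac7{48}$ otherwise. By (3.7),
$$E(\sigma)\le\tfrac7{96}\|y\|_2^2+o(N^2)\le\big(\tfrac79+o(1)\big)H .$$
Insert this and (3.6) into (3.5). Young's inequality absorbs the term $O(|a|\rho^2N)$ at the cost of $Ca^2\rho^4$. Proposition 6 then gives (3.4). ∎

## 4. Reduced dynamics and confinement

Let $\omega(t)$ be a solution that is close throughout a time interval. Its moments are $C^1$ in time, so $\theta(t)$ and $a(t)$ can be chosen $C^1$.

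Let $\bar\chi_a(\eta)$ be the mean-zero solution of $-\partial_\eta\bar\chi_a=\partial_au_a$. In particular $\bar\chi_0=-\frac13\sin3\eta$. Define
$$\chi_a=\zeta(s)\bar\chi_a(\eta),\qquad P=\int\chi_a\sigma,\qquad\gamma=\dot\theta-\Omega(a),\qquad\beta=\frac3{8\pi}.$$
By (3.3), $|P|\le CN$.

**Proposition 8.** *While the solution is close,*
$$|\gamma|\le C(N+|a|\rho^2),\tag{4.1}$$
$$\dot a=\beta P+O(\rho N+N^2),\tag{4.2}$$
$$\dot P=f'(a)+O(\rho^2N+N^2).\tag{4.3}$$

*Proof.* In the rotating frame, $w$ is transported by the stream function $\Psi_a+G\sigma+\gamma j$.

For a fixed smooth function $\chi$, put $\xi=-\partial_\eta(\chi\circ z_a)$. Stokes' formula gives $\int_{D_a}\{\chi,\psi\}=\int\xi\,(\psi\circ z_a)\,d\eta$ for $\psi\in C^1$. The weak form of the equation therefore reads
$$\frac d{dt}\int\chi w=\int\xi r_a\,d\eta+\int\sigma L_a\chi+\gamma\int w\{\chi,j\}+\int\sigma\{\chi,G\sigma\},\tag{4.4}$$
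where
$$L_a\chi=\{\chi,\Psi_a\}+\mathcal S_a\xi,\qquad\mathcal S_a\xi(x)=-\frac1{2\pi}\int\log|x-z_a(\eta)|\,\xi(\eta)\,d\eta .$$

We use three facts.

- After symmetrisation, the last term of (4.4) has a kernel bounded by $C\|\chi\|_{C^2(B)}$. That term is therefore $O(N^2)$.
- Single layer potentials with $C^1$ densities on the uniformly smooth curves $\partial D_a$ are uniformly Lipschitz. This includes the components of $\nabla G1_{D_a}$. So $L_a\chi$ is Lipschitz on $B$, with norm at most $C\|\chi\|_{C^2(B)}$.
- For any Lipschitz function $\psi$ on $B$, comparison with the nearest boundary point gives
$$\Big|\int\sigma\psi\Big|\le CN\sup_{\partial D_a}|\psi|+\operatorname{Lip}(\psi)\,N^2.\tag{4.5}$$

*Proof of (4.1).* Take $\chi=x_1x_2$. The left side of (4.4) vanishes, and $\int w\{\chi,j\}=\int w\,(x_2^2-x_1^2)$ is bounded away from zero. The terms not involving $\gamma$ are $O(|a|\rho^2+N)$.

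*Proof of (4.2).* Take $\chi=\phi$. The left side is $M'(a)\dot a$. Reflection symmetry gives $\int\xi r_a=0$ and $\int_{D_a}\{\phi,j\}=0$. So the third term is $O(|\gamma|N)$.

At $a=\delta=0$ we have $\xi=3\sin3\eta$. On the boundary, $\{\phi,\Psi_*\}=g_0^{-1}\xi\,\partial_s\Psi_*=-\frac3{16}\xi$. By (2.4) and (2.6),
$$L_0\phi=\Phi_1\xi=-\tfrac18\sin3\eta=\tfrac38\bar\chi_0\qquad\text{on }\partial K_* .$$

The boundary values of the layer potentials depend smoothly on $(a,q)$, because $\log|z_a(\eta)-z_a(\eta')|-\log|\sin\frac{\eta-\eta'}2|$ is smooth in all variables. Hence $L_a\phi-\frac38\chi_a=O(\rho)$ on $\partial D_a$. By (4.5),
$$M'(a)\dot a=\tfrac38P+O(\rho N+N^2+|\gamma|N).$$
This proves (4.2). In particular $|\dot a|\le CN$.

*Proof of (4.3).* Differentiate $P=\int\chi_aw-\int_{D_a}\chi_a$. Besides the right side of (4.4) with $\chi=\chi_a$, we obtain
$$\dot a\int\sigma\,\partial_a\chi_a-\dot a\int\bar\chi_a\,\partial_au_a\,d\eta .$$
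The first of these terms is $O(N^2)$. The second vanishes, because $\partial_au_a=-\partial_\eta\bar\chi_a$.

Now $\xi=\partial_au_a$. Since $|D_a|$ and $J(D_a)$ do not depend on $a$,
$$\int\xi r_a\,d\eta=f'(a),\qquad\int_{D_a}\{\chi_a,j\}=\partial_aJ(D_a)=0 .$$
So the third term of (4.4) is again $O(|\gamma|N)$.

On $\partial D_a$ we have $\{\chi_a,\Psi_a\}=g^{-1}\xi\,\partial_s\Psi_a=\partial_ah_a\,\partial_s\Psi_a$. Also $\mathcal S_a\xi=\partial_aG1_{D_a}$. The chain rule gives
$$\big(L_a\chi_a+\Omega'(a)j-\mu'(a)\big)\circ z_a=\partial_ar_a=O(\rho^2).$$
By (3.2) and (4.5), $\int\sigma L_a\chi_a=O(\rho^2N+N^2)$. This proves (4.3). ∎

The energy estimate needs the support to lie in $B$. The next lemma provides this. Its hypothesis contains no term of size $|a|$, which matters because $\int|a|\,dt$ is not small on the escape time scale.

**Lemma 9 (confinement).** *There are an open neighbourhood $U=-U$ of $K_*$ and a constant $c_1>0$, both independent of small $\varepsilon_0$, with the following property. Suppose that $\omega$ is close on $[0,T]$, that $\operatorname{supp}w(0)\subset U$, and that*
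$$\int_0^T(N+|a|\rho^2)\,dt\le c_1 .$$
*Then $\operatorname{supp}\omega(T)$ does not meet $\partial B$.*

*Proof.* By Lemma 5, we can choose $\psi_0>0$ with $\Psi_*\le-4\psi_0$ on $\partial B$. Let $U=\{x\in B:\Psi_*>-\psi_0\}$. For small $\varepsilon_0$ we have $|\Psi_a-\Psi_*|\le\psi_0$ on $B$. Also $B\setminus U$ is at distance at least $2r$ from $D_a$, for some fixed $r>0$.

Let $x\in B\setminus U$. The part of $\sigma$ within distance $r$ of $x$ has $L^1$ norm at most $N^2/r$. Apply the bound $\|\nabla G\varpi\|_\infty\le C\|\varpi\|_1^{1/2}\|\varpi\|_\infty^{1/2}$ to this part, and $\|\sigma\|_1\le CN$ to the rest. We obtain $|\nabla G\sigma(x)|\le CN$.

Let $x(t)$ be a trajectory in $\operatorname{supp}w(t)$. While it lies in $B\setminus U$,
$$\Big|\frac d{dt}\Psi_{a(t)}(x(t))\Big|=\big|\dot a\,\partial_a\Psi_a+\{\Psi_a,G\sigma+\gamma j\}\big|\le C(N+|a|\rho^2).$$
Between its last exit from $U$ and an arrival at $\partial B$, the quantity $\Psi_{a(t)}(x(t))$ would have to decrease by at least $\psi_0$. This is impossible if $c_1$ is small. ∎

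## 5. Proofs of the theorems

Given the initial datum, let $T\in[0,\infty]$ be the first time at which either $d_q(\omega(t))\ge\varepsilon_0$ or the support meets $\partial B$. If $T>0$, the solution is close up to time $T$. If in addition $T<\infty$ and Lemma 9 applies, then $T=T_{\rm esc}$.

Throughout, $\mathcal E=E(\omega_0)-E(K_q)$ denotes the conserved energy excess.

### Proof of Theorem 2

We may assume $d_q(\omega_0)<\varepsilon_0$. The support condition, the bound $0\le\omega_0\le1$ and the mass constraint give $\|\omega_0-1_{K_*}\|_1\le C\varepsilon_0$. Hence $\theta(0)=O(\varepsilon_0)$ modulo $\pi$, and $\operatorname{supp}w(0)\subset U$.

Since $\mathcal E>0$, inequality (3.4) shows that $a$ never vanishes on $[0,T)$. Choose $\theta$ so that $a>0$, and put $Z=a\rho$. Then (3.4) also gives
$$\sqrt{\mathcal E}+N+|P|\le CZ,\qquad\kappa a^2+\nu\delta\ge-C\rho^4.\tag{5.1}$$

We claim that $f'(a)\ge ca\rho^2$. For $\delta\ge0$ this follows directly from Proposition 6. For $\delta<0$ it follows from Proposition 6, (5.1) and the identity
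$$4\kappa a^2+2\nu\delta=3(\kappa a^2+\nu\delta)+\kappa a^2+\nu|\delta| .$$

By (5.1), the error in (4.3) is $O(a\rho^3)$. Since $\rho\ge a$, we conclude that
$$\dot P\ge ca\rho^2\ge cZ^{3/2}\ge c\big(|P|+\sqrt{\mathcal E}\big)^{3/2}.\tag{5.2}$$
Thus $P$ is increasing, and
$$T\le C\int_{\mathbb R}\big(|p|+\sqrt{\mathcal E}\big)^{-3/2}dp\le C\mathcal E^{-1/4}.$$

It remains to check confinement. By (5.1) and (5.2),
$$N+a\rho^2\le CZ\le C\dot P\,Z^{-1/2}\le C\dot P\,\big(|P|+\sqrt{\mathcal E}\big)^{-1/2}.$$
Also $|P|\le C\rho^2\le C\varepsilon_0$. Hence
$$\int_0^T(N+a\rho^2)\,dt\le C\int_{|p|\le C\varepsilon_0}|p|^{-1/2}dp\le C\sqrt{\varepsilon_0}\le c_1$$
for small $\varepsilon_0$. Lemma 9 gives $T=T_{\rm esc}$. ∎

### Proof of Theorem 1

Here $\delta=0$ and $\mathcal E=f(a_0)=\kappa a_0^4+O(a_0^6)>0$. Theorem 2 gives the upper bound.

By (5.1), (4.2) and (3.3), on $[0,T]$ we have
$$N+|\dot a|\le Ca^2,\qquad d_{1/2}(\omega(t))\asymp a(t).\tag{5.3}$$
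Therefore $a_0^{-1}-a(T)^{-1}\le CT$ and $a(T)\ge c\varepsilon_0$. This gives the lower bound for small $a_0$. ∎

### Proof of Theorem 3

Put $\ell=|\delta|^{1/2}$. For $\omega_0=1_{D_{0,k\delta}}$, symmetry gives $\theta(0)=a(0)=0$. By (2.6) and $\bar\chi_0=-\frac13\sin3\eta$,
$$\mathcal E=-\frac\pi{48}k^2\ell^4+O_k(\ell^6),\qquad P(0)=\frac\pi3k\ell^2 .$$

*Part (1).* At $a^2=\frac7{45}\ell^2$, the right side of (3.4) equals $-\frac{7\pi}{480}\ell^4+O(\ell^6)$. If $k^2<\frac7{10}$, this is less than $\mathcal E$ for small $\ell$. Hence $a^2<\frac7{45}\ell^2$ for as long as the solution is close.

Then (3.4) gives $N\le C\ell^2$, and (3.3) gives $d_q\le C\ell<\varepsilon_0$. By continuity, these bounds hold for as long as the support stays in $B$. Since $N+|a|\rho^2\le C\ell^2$, Lemma 9 keeps the support in $B$ until time $c\ell^{-2}$.

For the final assertion of the theorem, put $\sigma_0=\omega_0-1_{K_q}$. It has mean zero, so $E(\sigma_0)\ge0$. Therefore
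$$\mathcal E\ge\int\Psi^q\sigma_0\ge-Cc_0^2\ell^4 .$$
We may also take $|a(0)|+|\theta(0)|=O(\ell^2)$. For small $c_0$ the same argument applies.

*Part (2).* By (3.4), $N\le Ca^2+C_k\ell^2$ on $[0,T)$. Choose $L=L(k)\ge1$ large. By Propositions 6 and 8, whenever $a\ge L\ell$,
$$N+|\dot a|\le C_2a^2,\qquad\dot a\ge\beta P-C_2a^3,\qquad\dot P\ge2\kappa a^3.\tag{5.4}$$
Here $C_2$ and the required smallness of $\varepsilon_0$ do not depend on $k$.

We first show that the solution reaches this region. Rescale by $a=\ell A(\ell t)$ and $P=\ell^2Q(\ell t)$. While $|A|\le3L$, Proposition 8 gives
$$A'=\beta Q+O_k(\ell),\qquad Q'=4\kappa A^3-2\nu A+O_k(\ell),\qquad(A,Q)(0)=\big(0,\tfrac{\pi k}3\big).$$
The solution of the system without error terms satisfies
$$\frac\beta2Q^2=\kappa\Big(A^2-\frac7{45}\Big)^2+\frac\pi{48}\Big(k^2-\frac7{10}\Big).$$
Since $k^2>\frac7{10}$, its component $Q$ stays above a positive constant. So $A$ reaches $2L$ at some finite time $\tau_k$. At that time $Q>2A^2$, because $2\kappa/\beta=45\pi^2/14>25$.

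Let $t_1=\tau_k/\ell$. By Gronwall's inequality, the true rescaled solution stays within $O_k(\ell)$ of this one up to time $\min(T,t_1)$. On that interval $d_q=O_k(\ell)$ and $\int(N+|a|\rho^2)\,dt=O_k(\ell)$. Lemma 9 therefore gives $T>t_1$ for small $\ell$. Moreover,
$$a(t_1)>L\ell,\qquad P(t_1)>a(t_1)^2 .$$

Let $c_2=\min\{1,\kappa/(2C_2)\}$. In the region $\{a\ge L\ell,\ P\ge c_2a^2\}$, the estimates (5.4) give
$$\frac d{dt}(P-c_2a^2)\ge\kappa a^3>0,\qquad\dot a\ge\tfrac12\beta c_2a^2,$$
provided $\varepsilon_0$ is small, independently of $k$. So the solution stays in this region on $[t_1,T)$. Consequently
$$T-t_1\le C/\ell,\qquad\int_{t_1}^T(N+a\rho^2)\,dt\le C\int_{t_1}^T\dot a\,dt\le C\varepsilon_0 .$$
Lemma 9 gives $T_{\rm esc}=T\le C_k/\ell$. ∎

### Proof of Theorem 4

Now $\varepsilon_0$ is fixed, and constants may depend on it. Take the solutions of Theorem 1, with escape times $T\to\infty$ as $a_0\to0$.

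We have $P(0)=0$, and $\dot P\asymp a^3$ by (4.3) and (5.3). Put $W=P+a_0^2$. By (5.1), $W\le Ca^2$. Conversely, $|\frac d{dt}a^2|\le Ca^3\le C\dot P$ gives $a^2\le CW$. Thus $\dot W\asymp W^{3/2}$, and $W(T)\asymp1$. Integrating backwards,
$$a(T-t)\asymp(1+t)^{-1}\qquad(0\le t\le T),$$
uniformly in $a_0$.

Reflection combined with time reversal preserves the Euler equation. Hence
$$\omega^{a_0}(t,x)=\omega\big(T-t,\ e^{i\theta(T)}\bar x\big)$$
is a solution on $[0,T]$, supported in $B$. Put $\Theta^{a_0}(t)=\theta(T)-\theta(T-t)$. By (3.1), (4.1), (5.3) and the definition of $a$,
$$\|\omega^{a_0}(t)-1_{e^{i\Theta^{a_0}(t)}K_*}\|_1\le\frac C{1+t},\qquad\Big|\dot\Theta^{a_0}-\frac3{16}\Big|\le\frac C{(1+t)^2},\qquad\Big|\int x^3\omega^{a_0}(t)\Big|\ge\frac c{1+t}.\tag{5.5}$$

These solutions take values in $[0,1]$ and are equicontinuous in time for the weak-∗ topology. Along a sequence $a_0\to0$, they converge weak-∗ at every time. Their velocities and the angles $\Theta^{a_0}$ converge locally uniformly.

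The limit $\omega^0$ is therefore a bounded weak solution on $[0,\infty)$, and hence the Yudovich solution with its datum. It lies in $\mathcal A_{1/2}$, is supported in $B$, and satisfies (5.5).

The limiting angle is $\frac3{16}t+\Theta_\infty+O((1+t)^{-1})$. A fixed rotation removes $\Theta_\infty$, which gives the upper bound in the theorem. The lower bound follows from (5.5) and the inequality $|\int x^3\omega^0|\le Cd_{1/2}(\omega^0)$. That inequality follows from (3.1) when $d_{1/2}\le\varepsilon_0$, and is trivial otherwise.

Finally, $\int\omega^0(1-\omega^0)$ is conserved. It is bounded by the $L^1$ distance from $\omega^0(t)$ to any characteristic function, so letting $t\to\infty$ shows that it is zero. Thus $\omega^0(0)=1_D$ for a measurable set $D\subset B$. ∎
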